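\documentclass[twoside,11pt]{amsart}

\usepackage{amsmath,amssymb}

\def\demo{\noindent{\bf Proof. }}
\def\QED{\hfill$\square$\medskip}
\def\m{{\mathfrak m}}
\def\p{{\mathfrak p}}
\def\PP{{\mathbb P}}
\def\cO{{\mathcal O}}
\def\cB{{\mathcal B}}
\def\cC{{\mathcal C}}
\def\cE{{\mathcal E}}
\def\cF{{\mathcal F}}
\def\cG{{\mathcal G}}
\def\cI{{\mathcal I}}
\def\cJ{{\mathcal J}}
\def\cK{{\mathcal K}}
\def\cL{{\mathcal L}}
\def\cN{{\mathcal N}}
\def\cP{{\mathcal P}}
\def\cQ{{\mathcal Q}}
\def\cW{{\mathcal W}}
\def\sHom{{\mathcal H}om}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\maxdeg}{maxdeg}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Sym}{Sym}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
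\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Notation}[Theorem]{Notation and Discussion}
\newtheorem{Example}[Theorem]{Example}

\begin{document}

\baselineskip=16pt

\title[Multiplicity and regularity of normal graded domains]
{\Large\bf Multiplicity and regularity of normal graded domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\thanks{AMS 2020 {\em Mathematics Subject Classification}.
Primary 13D02; Secondary 13B22, 13D45, 13H15, 14M07.}

\begin{abstract}
We show that the Eisenbud-Goto conjecture fails for projectively normal varieties, in every characteristic. In fact, no polynomial in the multiplicity bounds the regularity of a normal standard graded domain, or the degrees of its defining equations. This remains true for rings of codimension two that satisfy Serre's conditions $(R_3)$ and $(S_s)$, for any fixed $s$. Our work extends to normal varieties the results of McCullough and Peeva. It also shows that the bound of Kwak and Park on the regularity of the structure sheaf does not hold for all normal varieties.
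\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the relation between the multiplicity of a normal standard graded domain and its Castelnuovo-Mumford regularity. The regularity bounds the degrees of the defining equations and of all their syzygies. It also bounds the degree from which the Hilbert function is a polynomial. The multiplicity is a much coarser invariant, as it can be computed after cutting down to dimension one with general linear forms. The problem is to decide which hypotheses on the ring allow the multiplicity to control the regularity.

Let $X\subset \PP^N$ be a nondegenerate projective variety over an algebraically closed field. In 1984 Eisenbud and Goto \cite{EG} conjectured that
\begin{equation}\label{EGbound}
\reg X\leq \deg X-\codim X+1.
\end{equation}
The inequality holds when the homogeneous coordinate ring of $X$ is Cohen-Macaulay. It holds for curves by a theorem of Gruson, Lazarsfeld, and Peskine \cite{GLP}, and for smooth surfaces in characteristic zero by work of Pinkham and Lazarsfeld \cite{P,L1}. For smooth varieties of any given dimension in characteristic zero there are bounds that are linear in the degree \cite{BM,BEL}. One consequence of (\ref{EGbound}) is the inequality
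\begin{equation}\label{KPbound}
\reg \cO_X\leq \deg X-\codim X .
\end{equation}
In characteristic zero, Kwak and Park proved (\ref{KPbound}) for smooth varieties \cite{KP}. Moraga, Park, and Song extended it to normal varieties with isolated ${\mathbb Q}$-Gorenstein singularities \cite{MPS}.

McCullough and Peeva disproved the conjecture, and showed that the regularity of a prime ideal is not bounded by any polynomial in its multiplicity \cite{MP}. Their examples come from Rees-like algebras, which are not normal; the singularities of these algebras are studied in \cite{MMM}. More counterexamples were found later (see \cite{CCMPV}, \cite{C}, \cite{HK}). As far as we know, none of them has been shown to be normal, and both (\ref{EGbound}) and (\ref{KPbound}) have remained open for normal varieties and even for projectively normal ones.

We prove that both inequalities fail for projectively normal varieties. Fix integers $s\geq 2$ and $n\geq 2$, and set $N=(2s+1)(n+1)+s$. For every large $k$ we construct a variety $X_k\subset\PP^N$ of codimension two whose homogeneous coordinate ring satisfies $(R_3)$ and $(S_s)$, with
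$$
\deg X_k\leq c\,k^2 \qquad\mbox{and}\qquad \reg X_k\geq k^n-N,
$$
where $c$ does not depend on $k$. Our examples say nothing about the smooth case of the conjecture.

In Section 2 we use general sections of a syzygy sheaf to produce a normal domain of codimension two with the same intermediate cohomology. This method goes back to Bourbaki and Kleiman \cite{K}, and Evans and Griffith used it to prescribe the local cohomology of normal domains \cite{EvG}. For us the essential point is that the sections need not generate the sheaf everywhere. They may fail to do so on a set of large codimension, and the multiplicity is still at most the square of the first Chern class.

In Section 3 we construct syzygy sheaves of fixed rank whose first Chern classes are linear in $k$ and whose regularity is at least of order $k^n$. Iterating a map of degree $k$ to reach the degree $k^n$ is a familiar device, known from the examples of Masser and Philippon for the Nullstellensatz (see \cite{Br}), and ideals whose regularity is a large power of their generating degree appear in \cite{CF}. The difficulty is to combine such growth with high depth. To do so we place the cohomology on a line bundle that is very negative along a subvariety of codimension $s+1$. The acyclicity lemma then provides a long exact sequence, which we lift to an ambient variety by mapping cones, in the spirit of the approximations of Auslander and Bridger \cite{AB}.

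In Section 4 we move these sheaves to projective space and prove the main result, Theorem~\ref{MAIN}. Here we borrow an idea of Eisenbud and Schreyer \cite{ES}: one pushes forward from a product, where the K\"unneth formula removes the unwanted cohomology.

\section{General sections and normal domains of codimension two}

The goal of this section is to pass from a sheaf on projective space to a normal graded domain, keeping track of the multiplicity. We begin with notation and some standard facts.

All schemes are of finite type over an algebraically closed field $K$ of arbitrary characteristic, and all sheaves are coherent. Let $S=K[x_0,\ldots,x_N]$ be standard graded, with homogeneous maximal ideal $\m$. Let $I\neq 0$ be a saturated homogeneous ideal, $R=S/I$, and $X=\Proj R$. We write $e(R)=\deg X$ for the multiplicity of $R$, and $\maxdeg I$ for the largest degree of a minimal homogeneous generator of $I$. The {\it regularity} of $R$ is
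$$
\reg R=\max\{i+j \mid H^i_\m(R)_j\neq 0\},
$$
and $\reg X=\reg I=\reg R+1\geq \maxdeg I$. Moreover,
\begin{equation}\label{lc}
H^i_\m(R)_j\cong H^i(\PP^N,\cI_X(j)) \qquad \mbox{for } 1\leq i\leq N-1 .
\end{equation}
If $\depth R\geq 2$, then $\reg R=\reg \cO_X$. A variety is {\it projectively normal} if its homogeneous coordinate ring is normal. We identify first Chern classes on $\PP^N$ with integers.

A sheaf $\cF$ has {\it no higher cohomology} if $H^i(\cF)=0$ for all $i>0$. We will use the following three facts.

\begin{itemize}
\item[(F1)] Let $0\to \cF_l\to\cdots\to\cF_0\to\cF\to 0$ be exact, and assume that the $\cF_i$ have no higher cohomology. Then $\cF$ has no higher cohomology, and the sequence of global sections is exact. One sees this by splitting into short exact sequences, starting from the left.

\item[(F2)] Let $\cF$ be a sheaf on $\PP^N$ such that $\cF(m)$ has no higher cohomology for all $m\geq 0$. Then $\cF$ is $N$-regular, so $\cF(N)$ is globally generated by Mumford's theorem \cite[1.8.3]{L2}.

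\item[(F3)] Let $0\to\cF_l\to\cdots\to\cF_0$ be a complex of vector bundles on a smooth variety. If it is exact outside a closed subset of codimension at least $l$, then it is exact. This is the acyclicity lemma of Peskine and Szpiro \cite[I.1.8]{PS}, applied at a generic point of the support of the positive homology.
\end{itemize}

The next lemma is well known.

\begin{Lemma}\label{general}
Let $\cF$ be a globally generated vector bundle of rank $g$ on a variety $U$ of dimension $d$. Then $\cF$ is generated by $g+d$ global sections.
\end{Lemma}

\demo
Choose a finite dimensional space $V$ of sections that generates $\cF$. The $g\times(g+d)$ matrices of rank less than $g$ form a set of codimension $d+1$. Hence the pairs $(x,\sigma)\in U\times V^{g+d}$ such that $\sigma$ does not generate $\cF$ at $x$ form a set of codimension $d+1$. This set cannot dominate $V^{g+d}$.
\QED

We now give the form of Bourbaki's theorem that we need (compare \cite{K} and \cite{EvG}). No generation hypothesis is made along the set $\Sigma$.

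\begin{Proposition}\label{Bourbaki}
Let $s\geq 2$ and $N\geq s+4$. Let $\cE$ be a sheaf on $\PP^N$ of rank $r$, and set $t=c_1(\cE)$. Assume the following:
\begin{itemize}
\item[(i)] $\depth \cE_x\geq \min\{s+1,\dim \cO_{\PP^N,x}\}$ for every point $x$ of the scheme $\PP^N$;
\item[(ii)] outside a closed set $\Sigma$ of codimension at least $6$, the sheaf $\cE(-1)$ is locally free and is generated by $H^0(\PP^N,\cE(-1))$;
\item[(iii)] $H^i(\cE(m))=0$ for $0<i<s$ and all $m$, while $H^s(\cE(m))\neq 0$ for some $m$.
\end{itemize}
Then $r-1$ general sections of $\cE$ give an exact sequence
\begin{equation}\label{Bseq}
0\to \cO^{\,r-1}\to \cE\to \cI_X(t)\to 0,
\end{equation}
and the saturated ideal $\p$ of $X$ has these properties:
\begin{itemize}
\item[(a)] $\p$ is a prime ideal of height two that contains no linear form;
\item[(b)] $R=S/\p$ satisfies $(R_3)$ and $(S_s)$, and in particular is normal;
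\item[(c)] $t\geq 1$ and $e(R)\leq t^2$.
\end{itemize}
\end{Proposition}

\demo
The sheaf $\cE$ is reflexive by (i). It is neither zero nor a line bundle by (iii), so $r\geq 2$. Write $U=\PP^N\setminus\Sigma$ and $V=H^0(\cE)$.

We first describe the degeneracy scheme on $U$ of a general map $\sigma:\cO^{r-1}\to\cE$. Let $x\in U$ be a closed point. Multiplying sections of $\cE(-1)$ by linear forms, we see from (ii) that $V\to \cE_x/\m_x^2\cE_x$ is surjective. Thus $V^{r-1}$ maps linearly onto the space of $1$-jets at $x$ of $r\times(r-1)$ matrices. The matrices of rank $r-2$ form a smooth locally closed set $Z$ of codimension $2$, and those of smaller rank form a set of codimension $6$ (empty if $r=2$). A linear map $K^N\to K^2$ fails to be surjective in codimension $N-1$. Therefore the jets that take a value in $Z$ and are not transversal to $Z$ have codimension $N+1$. Counting dimensions in $U\times V^{r-1}$, we find that a general $\sigma$ is transversal to $Z$ at all points of $U$, and has rank less than $r-2$ only in codimension at least $6$. So the subscheme of $U$ defined by the maximal minors of $\sigma$ is smooth of codimension $2$ away from a subset of codimension at least $6$ in $U$.

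In particular $\sigma$ is injective. Let $\cJ$ be its cokernel. For any point $x$ of $\PP^N$ write $d_x=\dim\cO_{\PP^N,x}$. If $d_x\leq 1$, then $\cJ_x$ is free of rank one. If $d_x\geq 2$, then (i) and the depth lemma give
$$
\depth \cJ_x\geq \min\{s+1,\,d_x-1\}\geq 1 .
$$
Hence $\cJ$ is torsion-free of rank one, and $\cJ\cong\cI_X(t)$ for a closed subscheme $X$ of codimension at least $2$. This gives (\ref{Bseq}). Applying the depth lemma again, we obtain
$$
\depth \cO_{X,x}\geq \min\{s,\,d_x-2\} \qquad\mbox{for all } x\in X .
$$
It follows that $X$ has pure codimension $2$ and satisfies $(S_s)$. By the Hilbert-Burch theorem, $X\cap U$ is defined by the maximal minors of $\sigma$. The singular locus of $X$ thus has codimension at least $6$ in $\PP^N$, and $X$ satisfies $(R_3)$.

From (\ref{lc}) and (\ref{Bseq}) we get $H^i_\m(R)_{m+t}\cong H^i(\cE(m))$ for $1\leq i\leq N-2$. Now (iii) shows that $X\neq\emptyset$ and $\depth R=s$. The punctured spectrum of $R$ is smooth over $X$, and $\dim R=N-1>3$. Therefore $R$ satisfies $(R_3)$ and $(S_s)$. By Serre's criterion $R$ is normal, and it is a domain because $R_0=K$. If $\p$ contained a linear form, then $R$ would be a hypersurface ring, which is impossible since $\depth R=s<\dim R$. This proves (a) and (b).

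Finally, $\cI_X(t)$ is generated on $U$ by the forms of degree $t$ in $\p$. So $t\geq 1$, and the common zeros of these forms lie in $X\cup\Sigma$, which has codimension $2$. Two general forms of degree $t$ in $\p$ are then a regular sequence, and $e(R)\leq t^2$.
\QED

\section{Syzygy sheaves of large regularity}

Here we construct the sheaves to which Proposition~\ref{Bourbaki} will be applied. They depend on a parameter $k$, but they live on a variety $Y$ that does not. We first describe the setting.

\begin{Notation}\label{setting}
Fix integers $s\geq 2$ and $n\geq 2$, and set $d=2s+1$. Consider the projective bundle
$$
\rho:\ T=\Proj\Sym\big(\cO\oplus\cO(1)^{s+1}\big)\longrightarrow \PP^s ,
$$
a smooth variety of dimension $d$. Write $\cO_T(a,b)$ for the tensor product of $\rho^*\cO(a)$ with the $b$-th power of the tautological line bundle. Then $\cO_T(1,0)$ and $\cO_T(0,1)$ are globally generated, and $\cO_T(1,1)$ is very ample. Let $E\cong\PP^s$ be the section of $\rho$ given by the projection onto the summand $\cO$. It has codimension $s+1$ in $T$, and $\cO_T(a,b)|_E\cong\cO_{\PP^s}(a)$. The summand $\cO(1)^{s+1}$ provides $s+1$ sections of $\cO_T(-1,1)$ whose common zero locus is $E$. For $b\geq 0$ the projection formula gives
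\begin{equation}\label{cohT}
H^i(T,\cO_T(a,b))\cong\bigoplus_{j=0}^{b}H^i(\PP^s,\cO(a+j))^{\binom{j+s}{s}} .
\end{equation}

By Lemma~\ref{general} we can fix a morphism $\pi:T\to\PP^d$ with $\pi^*\cO(1)\cong\cO_T(0,1)$. Set
$$
Y=T\times(\PP^d)^n, \qquad \cO_Y(1)=\cO_T(1,1)\boxtimes\cO(1)\boxtimes\cdots\boxtimes\cO(1).
$$
Let $p_1,\ldots,p_n:Y\to\PP^d$ be the projections, and let $p_0:Y\to\PP^d$ be the projection to $T$ followed by $\pi$. By Serre vanishing there is an integer $k_0\geq 1$ such that the bundles $\sHom(\Omega^u(u),\Omega^v(v))(m)$ on $\PP^d$ have no higher cohomology for $0\leq u,v\leq d$ and $m\geq k_0$.

Now let $k\geq k_0$. Let $\varphi:\PP^d\to\PP^d$ be the map that raises each coordinate to the $k$-th power. We regard $T$ as a closed subvariety of $Y$ through the embedding
$$
x\longmapsto \big(x,\ \varphi\pi(x),\ \varphi^2\pi(x),\ \ldots,\ \varphi^n\pi(x)\big).
$$
For a sheaf $\cF$ on $Y$ or on $T$ we write $\cF(m)=\cF\otimes\cO_Y(m)$. Notice that
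$$
\cO_Y(1)|_T\cong\cO_T(1,\kappa), \qquad\mbox{where } \kappa=1+k+\cdots+k^n .
$$
Finally, we set
$$
\cL=\cO_T(-k^n,0) \qquad\mbox{and}\qquad m_i=(2d+1)^i(d+1)k \quad\mbox{for } 0\leq i\leq s,
$$
as well as $b_0=d+1$ and $b_i=2d$ for $1\leq i\leq s$.
\end{Notation}

Although $\kappa$ has order $k^n$, the subvariety $T$ has a resolution on $Y$ whose twists are linear in $k$.

\begin{Lemma}\label{Koszul}
In the setting of \ref{setting}, let
$$
\cG=\bigoplus_{i=1}^n p_{i-1}^*\cO(-k)\otimes p_i^*\Omega^1(1).
$$
\begin{itemize}
\item[(a)] There is a map $\cG\to\cO_Y$ whose Koszul complex $\bigwedge^\bullet\cG$ is a resolution of $\cO_T$.
\item[(b)] For all $u,v$ and all $m\geq m_0$, the bundle $\sHom(\bigwedge^u\cG,\bigwedge^v\cG)(m)$ has no higher cohomology.
\end{itemize}
\end{Lemma}

\demo
The ideal of the diagonal of $\PP^d\times\PP^d$ is the image of a map $\cO(-1)\boxtimes\Omega^1(1)\to\cO$ \cite{B}. Pull this map back along $(\varphi p_{i-1},p_i)$ and take the sum over $i$. The resulting map $\cG\to\cO_Y$ defines the subscheme on which $p_i=\varphi p_{i-1}$ for all $i$, and this subscheme is $T$. Since $Y$ is smooth and $\codim T=nd=\rank\cG$, part (a) follows.

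The bundle in (b) is a direct sum of external tensor products, indexed by integers $0\leq u_i,v_i\leq d$ for $1\leq i\leq n$. Put $u_{n+1}=v_{n+1}=0$. The factor on $T$ is $\cO_T(m,\,m+k(u_1-v_1))$, and the factor on the $i$-th copy of $\PP^d$ is
$$
\sHom\big(\Omega^{u_i}(u_i),\Omega^{v_i}(v_i)\big)\big(m+k(u_{i+1}-v_{i+1})\big).
$$
All the twists are at least $m_0-dk=k\geq k_0$. By (\ref{cohT}) and the choice of $k_0$, no factor has higher cohomology. The K\"unneth formula now gives (b).
\QED

The line bundle $\cL(m)$ has negative degree on $E$ for all $m<k^n$. Away from $E$, however, both $\cL$ and its dual are globally generated after a single twist. Since $E$ has large codimension, this is enough to produce the following exact sequence.

\begin{Lemma}\label{coresolution}
In the setting of \ref{setting}, write $\cW_i=\cO_Y(m_i)^{b_i}|_T$. There is an exact sequence on $T$
$$
0\to\cL\to\cW_0\to\cW_1\to\cdots\to\cW_s .
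$$
\end{Lemma}

\demo
Let $U=T\setminus E$. The line bundle $\cL^{-1}(1)=\cO_T(k^n+1,\kappa)$ is globally generated. The line bundle
$$
\cL(1)\cong\cO_T(-1,1)^{\otimes(k^n-1)}\otimes\cO_T(0,\kappa-k^n+1)
$$
is globally generated on $U$. Hence $\cL^{\pm1}(m)|_U$ is globally generated for every $m\geq 1$.

Set $\cQ_0=\cL|_U$. For $0\leq i\leq s$ we construct exact sequences of vector bundles on $U$,
\begin{equation}\label{short}
0\to\cQ_i\to\cW_i|_U\to\cQ_{i+1}\to 0, \qquad \rank\cQ_{i+1}=d .
\end{equation}
Suppose that the sequences with index less than $i$ have been constructed. We claim that $\cQ_i^\vee(m_i)$ is globally generated. For $i=0$ this was shown above, so let $i\geq 1$. Taking determinants in (\ref{short}) gives $\det\cQ_i\cong\cL^{\pm1}(a_i)|_U$, where $a_0=0$ and $a_{j+1}=b_jm_j-a_j$. As the numbers $b_jm_j$ increase with $j$, induction shows that $0\leq a_{j+1}\leq b_jm_j$. In particular,
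$$
m_i-a_i\geq (2d+1)m_{i-1}-2d\,m_{i-1}\geq 1 .
$$
The bundle $\cQ_i$ is globally generated, being a quotient of $\cW_{i-1}|_U$. Therefore so is
$$
\cQ_i^\vee(m_i)\cong{\textstyle\bigwedge^{d-1}}\cQ_i\otimes\cL^{\mp1}(m_i-a_i),
$$
which proves the claim. Since $b_i=\rank\cQ_i+d$, Lemma~\ref{general} gives a surjection $\cO_U^{\,b_i}\to\cQ_i^\vee(m_i)$. Dualizing and twisting, we obtain the sequence (\ref{short}) with index $i$.

Splicing these sequences yields the asserted exact sequence on $U$. Because $T$ is smooth and $\codim E\geq 2$, its maps extend to $T$, and they still form a complex. This complex has length $s+1=\codim E$, so it is exact by (F3).
\QED

We now lift this sequence from $T$ to $Y$. The result is an $(s+1)$-st syzygy sheaf on $Y$ that has the same higher cohomology as $\cL$ in all nonnegative degrees.

\begin{Theorem}\label{syzygy}
In the setting of \ref{setting}, let
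$$
\cC_j=\bigoplus_{i=0}^{s}\big({\textstyle\bigwedge^{j-s+i}}\cG\big)(m_i)^{b_i}.
$$
There is a sheaf $\cK$ on $Y$ that fits into exact sequences
\begin{equation}\label{right}
0\to\cK\to\cC_s\to\cdots\to\cC_0\to\cN\to 0
\end{equation}
and
\begin{equation}\label{left}
0\to\cB\to\cK\to\cL\to 0 ,
\end{equation}
where $\cN$ is supported on $T$, and $\cB(m)$ has no higher cohomology for all $m\geq 0$.
\end{Theorem}

\demo
We use the sequence of Lemma~\ref{coresolution}. Set $\cN_0=\cW_0$ and $\cN_i=\coker(\cW_{i-1}\to\cW_i)$ for $1\leq i\leq s$. The induced map $\cN_i\to\cW_{i+1}$ has cokernel $\cN_{i+1}$. Its kernel is $\cL$ if $i=0$ and is zero if $0<i<s$. By Lemma~\ref{Koszul}(a), the complex $F^{(i)}=\bigwedge^\bullet\cG\otimes\cO_Y(m_i)^{b_i}$ resolves $\cW_i$.

We construct bounded complexes $C^{(0)},\ldots,C^{(s)}$ on $Y$, concentrated in nonnegative degrees. They will satisfy $H_0(C^{(i)})=\cN_i$, and each term of $C^{(i)}$ will be a sum of bundles $(\bigwedge^u\cG)(m_l)$ with $l\leq i$. Start with $C^{(0)}=F^{(0)}$. Assume that $C^{(i)}$ has been constructed for some $i<s$, and let $\cP$ be one of its terms. For $l\leq i$ we have $m_{i+1}-m_l\geq m_0$. By Lemma~\ref{Koszul}(b), the terms of $\sHom(\cP,F^{(i+1)})$ have no higher cohomology. Hence, by (F1), the functor $\Hom(\cP,-)$ preserves the exactness of $F^{(i+1)}\to\cW_{i+1}\to 0$. This is all that is used in the proof of the comparison theorem for projective resolutions. So the map $\cN_i\to\cW_{i+1}$ lifts to a morphism of complexes $C^{(i)}\to F^{(i+1)}$. Let $C^{(i+1)}$ be its mapping cone. The long exact sequence of homology gives
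$$
H_0(C^{(i+1)})=\cN_{i+1},\qquad H_1(C^{(i+1)})=\ker(\cN_i\to\cW_{i+1}),
$$
and $H_j(C^{(i+1)})\cong H_{j-1}(C^{(i)})$ for $j\geq 2$.

The complex $C^{(s)}$ has terms $\cC_j$. By induction, its homology is $\cN_s$ in degree $0$, is $\cL$ in degree $s$, and vanishes in all other degrees. Put
$$
\cN=\cN_s,\qquad \cK=\ker(\cC_s\to\cC_{s-1}),\qquad \cB={\rm im}(\cC_{s+1}\to\cC_s).
$$
Then (\ref{right}) and (\ref{left}) are exact, and the bundles $\cC_j$ with $j>s$ form a finite resolution of $\cB$. For $m\geq 0$ the bundles $\cC_j(m)$ have no higher cohomology, by Lemma~\ref{Koszul}(b) with $u=0$. The same then holds for $\cB(m)$ by (F1).
\QED

\section{Regularity of normal graded domains}

It remains to transfer $\cK$ to a projective space. Theorem~\ref{syzygy} gives no information on the cohomology of $\cK(m)$ for $m<0$. We make this cohomology irrelevant by first taking a product with $\PP^s$.

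\begin{Notation}\label{push}
Keep the setting of \ref{setting}, and let $N=(n+1)d+s$ be the dimension of $Y\times\PP^s$. Let $q:Y\times\PP^s\to Y$ be the projection. By Noether normalization there is a finite morphism $\nu:Y\times\PP^s\to\PP^N$ with $\nu^*\cO(1)\cong\cO_Y(1)\boxtimes\cO(1)$. We fix one, independently of $k$. It is flat, since its source and target are smooth of the same dimension. Thus the functor $\Phi=\nu_*q^*$ is exact and takes vector bundles on $Y$ to vector bundles on $\PP^N$. For every sheaf $\cF$ on $Y$, the K\"unneth formula gives
\begin{equation}\label{Kunneth}
H^i(\PP^N,\Phi(\cF)(m))\cong H^i(Y,\cF(m))\otimes H^0(\PP^s,\cO(m)) \quad\mbox{if } i<s \mbox{ or } m\geq 0 .
\end{equation}
\end{Notation}

\begin{Proposition}\label{sheaf}
Let $\cK$ be as in Theorem~\ref{syzygy}. The sheaf $\cE=\Phi(\cK)$ has the following properties.
\begin{itemize}
\item[(a)] $\depth\cE_x\geq\min\{s+1,\dim\cO_{\PP^N,x}\}$ for every point $x$.
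\item[(b)] Outside a closed set $\Sigma$ of codimension $nd$, the sheaf $\cE(N)$ is locally free and is generated by $H^0(\PP^N,\cE(N))$.
\item[(c)] $H^i(\cE(m))=0$ for $0<i<s$ and all $m$. If $i>0$ and $m\geq 0$, then $H^i(\cE(m))\neq 0$ if and only if $i=s$ and $m\leq k^n-s-1$.
\item[(d)] $\cE(k^n-1)$ is not globally generated.
\item[(e)] The rank of $\cE$ does not depend on $k$, and $c_1(\cE)=\alpha+\beta k$ for integers $\alpha$ and $\beta$ that do not depend on $k$.
\end{itemize}
\end{Proposition}

\demo
Applying $\Phi$ to (\ref{right}) shows that $\cE$ is locally an $(s+1)$-st syzygy, which gives (a).

Let $\Sigma=\nu(T\times\PP^s)$. This set has codimension $nd$ and contains the supports of $\Phi(\cN)$ and $\Phi(\cL)$. Outside $\Sigma$, the sheaf $\cE$ is locally free by (\ref{right}), and it coincides with its subsheaf $\Phi(\cB)$ by (\ref{left}). By (\ref{Kunneth}) and (F2), the sheaf $\Phi(\cB)(N)$ is globally generated. This proves (b).

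If $m<0$ and $i<s$, then $H^i(\cE(m))=0$ by (\ref{Kunneth}). If $m\geq 0$ and $i>0$, then (\ref{Kunneth}) and (\ref{left}) yield
$$
H^i(\cE(m))\cong H^i\big(T,\cO_T(m-k^n,m\kappa)\big)\otimes H^0(\PP^s,\cO(m)).
$$
By (\ref{cohT}), this is nonzero exactly when $i=s$ and $m-k^n\leq -s-1$. Part (c) follows.

Since $\nu$ is finite, the natural map $\nu^*\cE\to q^*\cK$ is surjective. So if $\cE(m)$ is globally generated, then so is $\cK(m)\boxtimes\cO(m)$, and hence so is $\cK(m)$. But $\cK(k^n-1)$ surjects onto $\cL(k^n-1)|_E\cong\cO_{\PP^s}(-1)$. This proves (d).

By (\ref{right}), and because $\codim\Sigma\geq 2$, the rank and the first Chern class of $\cE$ are alternating sums of those of the bundles $\Phi(\cC_j)$ for $0\leq j\leq s$. The rank of $\cC_j$ does not depend on $k$. By the definitions of $\cG$ and of the $m_i$, we have $c_1(\cC_j)=\xi_j+k\eta_j$ for divisor classes $\xi_j,\eta_j$ on $Y$ that do not depend on $k$. For any vector bundle $\cP$ on $Y\times\PP^s$, the Riemann-Roch theorem on the preimage of a line gives
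$$
c_1(\nu_*\cP)=(\rank\cP)\,c_1(\nu_*\cO)+c_1(\cP)\cdot c_1(\nu^*\cO(1))^{N-1}.
$$
Taking $\cP=q^*\cC_j$, we obtain (e).
\QED

We can now prove our main result.

\begin{Theorem}\label{MAIN}
Let $K$ be an algebraically closed field, and let $s\geq 2$ and $n\geq 2$ be integers. Set $N=(2s+1)(n+1)+s$ and $S=K[x_0,\ldots,x_N]$. There is a constant $c$ such that for every sufficiently large integer $k$ there exists a homogeneous prime ideal $\p\subset S$ of height two, containing no linear form, with the following properties:
\begin{itemize}
\item[(a)] $R=S/\p$ satisfies $(R_3)$ and $(S_s)$, and in particular is normal;
\item[(b)] $e(R)\leq c\,k^2$;
\item[(c)] $\reg\p\geq\maxdeg\p\geq k^n-N$;
\item[(d)] the Hilbert function of $R$ differs from its Hilbert polynomial in some degree $j\geq k^n-N-s-1$.
\end{itemize}
\end{Theorem}

\demo
Take $k\geq k_0$ with $k^n\geq N+2$, and let $\cE$ be as in Proposition~\ref{sheaf}, say of rank $r$. Since $nd\geq 10$, parts (a), (b), and (c) of that proposition show that $\cE(N+1)$ satisfies the hypotheses of Proposition~\ref{Bourbaki}. We obtain a prime $\p$ of height two without linear forms for which (a) holds. Moreover $e(R)\leq t^2$, where
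$$
1\leq t=c_1(\cE(N+1))=\alpha+\beta k+r(N+1).
$$
As $\alpha$, $\beta$, and $r$ do not depend on $k$, this proves (b).

For every $m$, twisting (\ref{Bseq}) gives an exact sequence
\begin{equation}\label{final}
0\to\cO(m-N-1)^{r-1}\to\cE(m)\to\cI_X(m+t-N-1)\to 0 .
\end{equation}
First let $m=k^n-1$. The sheaf on the left is then globally generated and has no higher cohomology. The one in the middle is not globally generated, by Proposition~\ref{sheaf}(d). Hence the one on the right is not globally generated either. It follows that
$$
\maxdeg\p\geq m+t-N\geq k^n-N,
$$
which is (c).

Next let $m=k^n-s-1$ and $j=m+t-N-1$, so that $j\geq k^n-N-s-1$. Since $m\geq 1$, the sheaf on the left of (\ref{final}) has no higher cohomology. By (\ref{lc}) and Proposition~\ref{sheaf}(c), we have $H^i_\m(R)_j\neq 0$ if and only if $i=s$. The Grothendieck-Serre formula \cite[4.4.3]{BH} says that the Hilbert function and the Hilbert polynomial of $R$ differ in degree $j$ by $\sum_i(-1)^i\dim_K H^i_\m(R)_j$. This sum is nonzero, and (d) follows.
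\QED

Since $n$ is arbitrary, there is no polynomial bound.

\begin{Corollary}\label{nopoly}
Let $\Theta$ be a real polynomial in one variable, and let $s\geq 2$. There is a homogeneous prime ideal $\p$ of height two in a polynomial ring $S$ over $K$, containing no linear form, such that $S/\p$ satisfies $(R_3)$ and $(S_s)$ and
$$
\reg\p\geq\maxdeg\p>\Theta(e(S/\p)).
$$
\end{Corollary}

\demo
Choose $\delta\geq 1$ with $\deg\Theta\leq\delta$, and apply Theorem~\ref{MAIN} with $n=2\delta+1$. Then $\Theta(e(S/\p))$ is at most a constant multiple of $k^{2\delta}$, whereas $\maxdeg\p\geq k^{2\delta+1}-N$. It suffices to take $k$ large.
\QED

In geometric terms we obtain the following.

\begin{Corollary}\label{geometric}
For every real polynomial $\Theta$ there is a nondegenerate projectively normal variety $X$ of codimension two over $K$, smooth in codimension three, such that
$$
\reg X-1=\reg\cO_X>\Theta(\deg X).
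$$
In particular, the inequalities $(\ref{EGbound})$ and $(\ref{KPbound})$ both fail for projectively normal varieties.
\end{Corollary}

\demo
Apply Corollary~\ref{nopoly} to $\Theta+1$, and let $X=\Proj S/\p$. Since $\depth S/\p\geq 2$, we have $\reg\cO_X=\reg S/\p=\reg\p-1$.
\QED

We close with two examples. The first is the smallest counterexample that Theorem~\ref{MAIN} provides; we have not tried to minimize its dimension.

\begin{Example}
Let $s=2$ and $n=3$. Then $T$ is a $\PP^3$-bundle over $\PP^2$, the ambient variety is $Y=T\times(\PP^5)^3$, and $N=22$. Theorem~\ref{MAIN} gives projectively normal varieties $X_k\subset\PP^{22}$ of dimension $20$ with
$$
\deg X_k\leq c\,k^2 \qquad\mbox{and}\qquad \reg X_k\geq k^3-22 .
$$
They violate (\ref{EGbound}) for all large $k$. Thus, in contrast to the bounds of \cite{BM} and \cite{BEL} for smooth varieties, no bound that is linear in the degree holds for projectively normal varieties, even within a fixed projective space.
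\end{Example}

\begin{Example}
Corollary~\ref{nopoly} yields normal counterexamples of every codimension $h\geq 2$. Let $R=S/\p$ be as in that corollary, and let $R'$ be the tensor product over $K$ of $R$ with $h-2$ copies of $K[u,v,w]/(uv-w^2)$. Since $K$ is algebraically closed, $R'$ is a normal domain. Its defining ideal $\p'$ has height $h$ and contains no linear form, and $e(R')=2^{h-2}e(R)$. Setting the new variables equal to zero maps $\p'$ onto $\p$, so $\maxdeg\p'\geq\maxdeg\p$. Hence $\maxdeg\p'$ is not bounded by any polynomial in $e(R')$.
\end{Example}

\end{document}
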